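\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\bb}{\mathbf b}
\newcommand{\rr}{\mathbf r}

\begin{document}

\title[Magnetic Schr\"odinger operators with critical potentials]{Inverse problems for magnetic Schr\"odinger operators with critical potentials in arbitrary transversally anisotropic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

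\begin{abstract}
We prove that on every conformally transversally anisotropic manifold of dimension $n\ge3$, the Cauchy data of a magnetic Schr\"odinger operator determine an electric potential in $L^{n/2}$ and, up to gauge, a magnetic potential in $L^n$. The exponents are scale invariant, the potentials may be large and complex, and no geometric condition is placed on the transversal manifold. The result extends to infinitesimally form bounded potentials in $L^{1+\e}$ and $L^{2+\e}$, respectively.

In the first part of the paper we construct complex geometric optics solutions for all but a small proportion of the transversal eigenmodes. In the second part we prove a rigidity theorem for the complex transport equation. It holds in the presence of conjugate points and trapping, and takes the place of injectivity of the geodesic ray transform.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

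Consider a smooth compact Riemannian manifold $(M,g)$ with boundary, $\dim M=n\ge3$. For a complex $1$-form $A$ and a complex function $q$, the magnetic Schr\"odinger operator
\[
L_{g,A,q}u=-\Delta_gu+id^*(Au)-i\langle A,du\rangle+(\langle A,A\rangle+q)u
\]
is associated with the bilinear form
\[
\mathcal B_{A,q}(u,v)=\int\big(\langle du+iAu,dv-iAv\rangle+quv\big)\,dV,
\]
where $\langle\cdot,\cdot\rangle$ is the bilinear extension of the metric. We use the following class of coefficients.

\begin{defn}
A function $V\ge0$ belongs to $\mathcal V(M)$ if $V\in L^p(M)$ for some $p>2$ and, for every $\e>0$,
\begin{equation}\label{form}
\|Vu\|_{L^2}\le\e\|du\|_{L^2}+C_\e\|u\|_{L^2},\qquad u\in H^1(M).
\end{equation}
\end{defn}

By Sobolev's inequality, $\mathcal V(M)$ contains all nonnegative functions in $L^n(M)$. It also contains much more singular ones, such as $\operatorname{dist}(\cdot,\Sigma)^{-\theta}$ with $0<\theta<1$ and $\Sigma$ a compact submanifold of codimension two.

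When $|A|+|q|^{1/2}\in\mathcal V(M)$, the form $\mathcal B_{A,q}$ is bounded on $H^1(M)$. The magnetic normal derivative of a weak solution $u\in H^1(M)$ of $L_{g,A,q}u=0$ is the functional $v|_{\p M}\mapsto\mathcal B_{A,q}(u,v)$ on $H^{1/2}(\p M)$. The Cauchy data set $C_{g,A,q}$ consists of the pairs formed by $u|_{\p M}$ and this functional. It is unchanged when $A$ is replaced by $A+d\varphi$, with $\varphi$ smooth and $e^{i\varphi}|_{\p M}=1$. The inverse problem is to recover $(A,q)$ modulo such gauge transformations.

For Euclidean domains, uniqueness goes back to \cite{Sun,NSU}. It was proved for $A,q\in L^\infty$ in \cite{KU14}, and for $n=3$, small $A\in W^{s,3}$, $s>0$, and $q\in W^{-1,3}$ in \cite{Hab}. On manifolds, the method of complex geometric optics was developed in \cite{DKSaU,DKLS} in the following setting.

\begin{defn}
The manifold $(M,g)$ is conformally transversally anisotropic if $M\subset\R\times M_0$ and $g=c(dx_1^2+g_0)$, where $c>0$ is smooth and $(M_0,g_0)$ is a smooth compact connected manifold with nonempty boundary.
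\end{defn}

Our starting point is the work of Krupchyk and Uhlmann \cite{KU}. They recover $dA$ and $q$ for $A,q\in L^\infty$ when $M_0$ is simple. When the geodesic ray transform on $M_0$ is injective, they recover $dA$ for continuous $A$, and the gauge class of $A$ if $q$ is known, extending \cite{Cek}. Under such an injectivity assumption, H\"older continuous $A$ and continuous $q$ are treated, with partial data, in \cite{SY}. The case of $A=0$, $q\in L^{n/2}$ and simple $M_0$ is in \cite{DKS}.

Recently a continuation method for Green kernels has settled the smooth problem on arbitrary manifolds \cite{O1,O2,CJLT,CFKU}. In particular, \cite{CFKU} recovers smooth $A$ and $q$ from local data, and recovers $q\in L^\infty$ when $A$ is smooth and known. These theorems do not cover discontinuous magnetic potentials. Our main result removes both the boundedness of the potentials and the conditions on $M_0$ from the two theorems of \cite{KU}.

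\begin{thm}\label{main}
Let $(M,g)$ be any conformally transversally anisotropic manifold of dimension $n\ge3$. For $j=1,2$, let
\[
A^{(j)}\in L^n(M,T^*M\otimes\C),\qquad q^{(j)}\in L^{n/2}(M,\C),
\]
or, more generally, let $|A^{(j)}|+|q^{(j)}|^{1/2}\in\mathcal V(M)$. If $C_{g,A^{(1)},q^{(1)}}=C_{g,A^{(2)},q^{(2)}}$, then
\[
q^{(1)}=q^{(2)},\qquad A^{(2)}=A^{(1)}+d\varphi
\]
for some $\varphi\in H^1(M,\C)$ with $e^{i\varphi}|_{\p M}=1$.
\end{thm}

The exponents $n$ and $n/2$ are the smallest for which $\mathcal B_{A,q}$ is bounded on $H^1$ for all potentials in the corresponding Lebesgue spaces.

The first difficulty is that the Carleman estimate of \cite{KU} cannot absorb an unbounded $A$. We show that at frequency $\lambda$ the estimate does hold after imposing $\e\lambda^{n-2}$ linear conditions. A unit spectral window of the transversal Laplacian contains on average about $\lambda^{n-2}$ eigenfunctions, so these conditions hardly affect a trace over the window. The argument combines Schatten class bounds of Kato--Seiler--Simon type \cite{Sim} with spectral cluster estimates, which were used for this inverse problem in \cite{DKS}, and with weights adapted to the characteristic set, as in \cite{HT,Hab}. Pseudodifferential amplitudes were used in \cite{NSU}.

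The second difficulty is that we have no injective ray transform at our disposal. Let $(N,g_0)$ be a smooth closed connected manifold of dimension $n-1\ge2$. Let $X$ generate the geodesic flow $\phi_t$ on the unit sphere bundle $SN$, and put
\[
D=\p_{x_1}-iX\quad\text{on }\R\times SN.
\]
A distribution has degree at most $m$ if it is a polynomial of degree at most $m$ in the direction $\omega\in S_{x'}N$.

\begin{thm}\label{transport}
Let $u$ be a compactly supported distribution on $\R\times SN$. Assume that $Du$ has degree at most one and vanishes over $\R\times N_0$, for some nonempty open set $N_0\subset N$. Then $u$ is independent of $\omega$ and vanishes over $\R\times N_0$.
\end{thm}

We first show that compact support in $x_1$ forces analyticity in $\omega$. We then propagate the vanishing of the high spherical harmonics from $N_0$. Both steps use the Pestov identity in the form given in \cite{PSU}. Weights depending on the degree of the harmonic were introduced in \cite{PS}, and a conformal change to negative curvature also appears in \cite{CFKU}. A two step scheme of the same kind, holomorphic extension in the fibres followed by propagation, is used for tensor tomography on simple manifolds in \cite{TT}.

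One would like to have Theorem \ref{main} on every compact manifold and with local data. We do not prove this: our argument needs the weight $x_1$ and data on the whole boundary. Nor do we treat $p=2$, or distributional $q$ as in \cite{Hab}.

Section \ref{s2} contains the Carleman estimate, and Section \ref{s3} the construction of solutions. Theorem \ref{transport} is proved in Sections \ref{s4} and \ref{s5}. We recover the magnetic field in Section \ref{s6}, and the electric potential and the boundary values of the gauge in Section \ref{s7}. Appendix \ref{app} proves a regularity result for the transport equation.

\section{Carleman estimates on subspaces of small codimension}\label{s2}

We may assume that $c=1$. Indeed, the substitution $u\mapsto c^{-(n-2)/4}u$ keeps $A$, replaces $q$ by $cq$ plus a fixed smooth function, and changes the Cauchy data in a way independent of the potentials; see \cite[Section 6]{KU}. Let $N$ be the double of $M_0$, with a smooth extension of $g_0$, and let $N_0=N\setminus M_0$. Choose $R$ so that $M\subset(-R,R)\times M_0$, and set
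\[
I=(-2R,2R),\qquad J=(-3R,3R),\qquad\Omega=I\times N.
\]
Extend the potentials by zero to $\R\times N$ and fix
\[
V=1_M+\sum_{j=1,2}\big(|A^{(j)}|+|q^{(j)}|^{1/2}\big)\in L^p,\qquad 2<p<\infty.
\]
We call a pair $(A,q)$ \emph{dominated} if $|A|\le CV$ and $|q|\le CV^2$. The $L^2$ product and norm are denoted by $(\cdot,\cdot)$ and $\|\cdot\|$, and
\[
\|u\|_\lambda=\|u\|+\lambda^{-1}\|du\|,\qquad\tn u=\|u\|_\lambda+\|Vu\|.
\]
We write $\|\cdot\|_{-1,\lambda}$ for the norm on $H^{-1}(\Omega)$ dual to $\|\cdot\|_\lambda$. By \eqref{form},
\begin{equation}\label{small}
\lambda^{-1}\|Vu\|\le o(1)\|u\|_\lambda,\qquad\lambda\to\infty.
\end{equation}

Let $\mu=\sqrt{-\Delta_{g_0}}$ on $N$, with orthonormal eigenfunctions $e_k$ and eigenvalues $\mu_k$. For every pseudodifferential operator $B$ of order zero on $N$,
\begin{equation}\label{cluster}
\sum_{\lambda\le\mu_k<\lambda+1}|Be_k(x')|^2\le C_B(1+\lambda)^{n-2}.
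\end{equation}
For $B=1$ this is H\"ormander's bound \cite{H68}. It is an $L^2\to L^\infty$ estimate for the spectral projection, so the general case follows from the uniform boundedness of $B\chi(\mu/\lambda)$ on $L^\infty$ for $\chi\in C_0^\infty(0,\infty)$.

Let $(A,q)$ be dominated and $L=L_{g,A,q}$. Write
\[
L_\lambda=(2\lambda)^{-1}e^{\lambda x_1}Le^{-\lambda x_1}=P_\lambda+W_\lambda,
\qquad P_\lambda=(2\lambda)^{-1}\big(\mu^2-(\p_{x_1}-\lambda)^2\big),
\]
so that
\begin{equation}\label{W}
(W_\lambda u,w)=\frac1{2\lambda}\int\Big(i\langle A,u\,d\bar w-\bar w\,du+2\lambda u\bar w\,dx_1\rangle+(\langle A,A\rangle+q)u\bar w\Big)dV.
\end{equation}
For $0<\delta\le1$ and $\lambda\ge1/\delta$ we introduce the multipliers
\[
\Lambda=\Lambda_{\lambda,\delta}=\delta^{-1}+|i\p_{x_1}|+|\mu-\lambda|,\qquad\Pi=1_{\{\Lambda\le\lambda\}}
\]
on $\R\times N$. They satisfy
\begin{equation}\label{high}
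\|u\|_\lambda+\lambda\|(1-\Pi)u\|+\|d(1-\Pi)u\|\le C\|\Lambda u\|.
\end{equation}

\begin{lem}\label{count}
Let $0\le V'\le V$ and $\theta>0$. For all large $\lambda$ there is a closed subspace $Y\subset H^1(\R\times N)$, of codimension at most $C\theta^{-p}\delta^{p-2}\lambda^{n-2}\|V'\|_{L^p}^p$, on which
\[
\|V'u\|+\lambda^{-1}\|V'd\Pi u\|\le\theta\|\Lambda u\|.
\]
The constant $C$ depends only on $N$ and $p$.
\end{lem}

\begin{proof}
Let $\mathfrak d=(1,\lambda^{-1}d)$. For $r=2^j/\delta\le\lambda$, $j\ge0$, put $\Pi_r=1_{\{r\le\Lambda<2r\}}\Pi$. This projection involves an interval of length $O(r)$ of frequencies in $x_1$, and $O(r)$ unit intervals of values $\mu\le2\lambda$. By \eqref{cluster}, the linear map $F\mapsto F\mathfrak d\Pi_r$ has norm $O((r^2\lambda^{n-2})^{1/2})$ from $L^2$ to the Hilbert--Schmidt class. It has norm $O(1)$ from $L^\infty$ to the bounded operators. Interpolating and summing over $r$, we obtain the Schatten norm bound
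\[
\|V'\mathfrak d\Pi\Lambda^{-1}\|_{S_p}\le C\sum_rr^{2/p-1}\lambda^{(n-2)/p}\|V'\|_{L^p}
\le C\delta^{1-2/p}\lambda^{(n-2)/p}\|V'\|_{L^p}.
\]
Thus the number of singular values exceeding $\theta/4$ obeys the stated bound. Define $Y$ by requiring $\Lambda u$ to be orthogonal to the corresponding singular vectors. Finally, $\|V(1-\Pi)u\|\le o(1)\|\Lambda u\|$ by \eqref{form} and \eqref{high}.
\end{proof}

\begin{lem}\label{slab}
Let $S=\{|x_1-a|\le3\delta\}$. For all large $\lambda$, we have
\[
\|w\|_\lambda\le C\|\Lambda^{-1}L_\lambda^*w\|
\]
for all $w\in H^1(\R\times N)$ which are supported in $S$ and satisfy a set of at most $C\delta^{p-2}\lambda^{n-2}\int_SV^p$ continuous linear conditions. Here $C$ is independent of $a,\delta,\lambda$.
\end{lem}

\begin{proof}
The symbol of $P_\lambda$ is $(2\lambda)^{-1}(\mu-\lambda+i\xi_1)(\mu+\lambda-i\xi_1)$. For $|\xi_1|\ge c_0/\delta$ its modulus is at least $c\Lambda(1+(|\xi_1|+\mu)/\lambda)$, with $c>0$ depending only on $c_0$. Each coefficient $w_k(x_1)$ of $w$ in the basis $e_k$ is supported in an interval of length $6\delta$, and so
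\[
\int_{|\xi_1|\le c_0/\delta}|\widehat w_k|^2\,d\xi_1\le Cc_0\int|\widehat w_k|^2\,d\xi_1.
\]
Fixing $c_0$ small gives $\|w\|_\lambda\le C\|\Lambda^{-1}P_\lambda^*w\|$.

Take $Y$ from Lemma \ref{count} with $V'=1_SV$. For $u\in Y$, formulas \eqref{W}, \eqref{small} and \eqref{high} give
\begin{align*}
|(W_\lambda u,w)|&\le C\big(\|V'u\|+\lambda^{-1}\|V'd\Pi u\|\big)\|w\|_\lambda
+C\big(\|d(1-\Pi)u\|+\|V'u\|\big)\lambda^{-1}\|Vw\|\\
&\le(C\theta+o(1))\|\Lambda u\|\|w\|_\lambda.
\end{align*}
Impose the conditions $(W_\lambda u,w)=0$ for $u$ in the orthogonal complement of $Y$ with respect to $\|\Lambda\cdot\|$. Then $\|\Lambda^{-1}W_\lambda^*w\|\le(C\theta+o(1))\|w\|_\lambda$, which can be absorbed for a small fixed $\theta$.
\end{proof}

\begin{prop}\label{carl}
Let $\e>0$. For all large $\lambda$ there is a closed subspace of $H_0^1(\Omega)$, of codimension at most $\e\lambda^{n-2}$, whose elements, extended by zero, satisfy
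\[
\|w\|_\lambda\le C_\e\|\Lambda_{\lambda,1}^{-1}L_\lambda^*w\|.
\]
\end{prop}

\begin{proof}
Let $a_j$ run over $\delta\Z\cap I$. Choose $\chi_j(x_1)$ equal to one for $|x_1-a_j|\le2\delta$ and supported in $|x_1-a_j|\le3\delta$. For a constant $\kappa>0$ put
\[
\psi_j=\frac\kappa2\big(x_1^2-(x_1-a_j)^2\big),\qquad w_j=e^{\psi_j}\chi_jw,\qquad\lambda_j=\lambda-\kappa a_j.
\]
Since $\psi_j$ is affine with slope $\kappa a_j$,
\[
\frac{\lambda_j}\lambda L_{\lambda_j}^*w_j=e^{\psi_j}\chi_jL_\lambda^*w+e^{\psi_j}[L_\lambda^*,\chi_j]w.
\]
Require each $w_j$ to satisfy the conditions of Lemma \ref{slab} with parameter $\lambda_j$. The slabs have bounded overlap, so for large $\lambda$ there are at most $C\delta^{p-2}\lambda^{n-2}\|V\|_{L^p}^p$ conditions in all. Fix $\delta$ so that this is at most $\e\lambda^{n-2}$.

The weights $\Lambda_{\lambda_j,\delta}$ and $\Lambda_{\lambda,1}$ are comparable uniformly in $\lambda$. Multiplication by a fixed function in $C_0^\infty(\R_{x_1})$ is uniformly bounded for $\|\Lambda\cdot\|$, and hence for $\|\Lambda^{-1}\cdot\|$.

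The commutator is bounded pointwise by $C_\delta(|w|+\lambda^{-1}|dw|+\lambda^{-1}V|w|)$ and is supported where $|x_1-a_j|\ge2\delta$. At such a point choose $a_l$ with $|x_1-a_l|\le\delta$. Then $w=e^{-\psi_l}w_l$ nearby, and $\psi_j-\psi_l\le-\kappa\delta^2$. For large $\lambda$ we therefore get
\[
\|w_j\|_\lambda\le C_{\delta,\kappa}\|\Lambda_{\lambda,1}^{-1}L_\lambda^*w\|+C_\delta e^{-\kappa\delta^2}\max_l\|w_l\|_\lambda.
\]
Choosing $\kappa$ large proves the estimate.
\end{proof}

\begin{prop}\label{solve}
Let $\e>0$. For all large $\lambda$ there is a linear map $F\mapsto r\in H^1(\Omega)$, defined on a subspace of $H^{-1}(\Omega)$ of codimension at most $2\e\lambda^{n-2}$, such that
\[
L_\lambda r=F\ \text{ in }\Omega,\qquad\tn r\le C_\e\|F\|_{-1,\lambda}.
\]
\end{prop}

\begin{proof}
Let $Y$ be the subspace of Proposition \ref{carl}. The Riesz representation theorem gives $r\in H^1(\R\times N)$, linear in $F$, with $\|\Lambda_{\lambda,1}r\|\le C_\e\|F\|_{-1,\lambda}$ and $(r,L_\lambda^*w)=(F,w)$ for $w\in Y$. Thus $L_\lambda r-F$ lies in the annihilator of $Y$, and it vanishes under at most $\e\lambda^{n-2}$ conditions on $F$. By Lemma \ref{count} with $\delta=1$ and $\theta$ large, at most $\e\lambda^{n-2}$ further conditions ensure that $\|Vr\|\le C_\e\|\Lambda_{\lambda,1}r\|$.
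\end{proof}

After reflection in $x_1$, the proposition applies to $L_\lambda^*$ as well.

\section{Complex geometric optics solutions for most transversal modes}\label{s3}

For $\lambda\in\mathbb N$, let $E_\lambda$ be the span of the $e_k$ with $\lambda\le\mu_k<\lambda+1$. We write $\tr Q(e)$ for the trace of a quadratic form $Q$ on $E_\lambda$. For a sequence $c_\lambda$ put
\[
\Av c_\lambda=\lim_{T\to\infty}\frac{\operatorname{vol}(N)}{\#\{k:\mu_k<T\}}\sum_{\lambda<T}c_\lambda,
\]
with the upper limit understood for nonnegative sequences. Weyl's law gives $\Av\lambda^{n-2}<\infty$. We give the fibres of $SN\simeq S^*N$ measure one. If $B,B'$ have order zero and principal symbols $b,b'$, then
\begin{equation}\label{weyl}
\Av\tr\int_NF\,Be\,\overline{B'e}=\int_{SN}Fb\overline{b'},\qquad F\in L^1(N).
\end{equation}
For smooth $F$ this is the local Weyl law \cite[Chapter 15]{Zw}, and it extends to $L^1$ by \eqref{cluster}. The same bound allows us to integrate \eqref{weyl} in a parameter $x_1$.

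For a $1$-form $\alpha$ on $\R\times N$ define $\ell_\alpha(x,\omega)=\alpha(\p_{x_1})-i\alpha(\omega)$, so that $\ell_{d\varphi}=D\varphi$. Given $b\in C^\infty(\overline I\times SN)$, choose a smooth family $B(x_1)$ of operators of order zero with principal symbols $b(x_1,\cdot)$, and set
\[
U_b^\pm e=B(x_1)\exp\big(\mp(\mu-\lambda)x_1\big)e,\qquad e\in E_\lambda.
\]
In this section, norms of functions of $x$ are taken over $\Omega$.

\begin{lem}\label{quasi}
With constants independent of $b$, we have
\begin{align}
\|U_b^\pm e\|_\lambda&\le(C\|b\|_{L^\infty}+o(1))\|e\|,\label{q1}\\
\Av\tr\|FU_b^\pm e\|^2&\le C\|Fb\|^2,\qquad F\in L^2(\Omega),\label{q2}\\
\Av\tr\|L_\lambda U_b^+e\|_{-1,\lambda}^2&\le C\|(D+i\ell_A)b\|^2,\label{q3}\\
\Av\tr\|L_\lambda^*U_{\bar b}^-e\|_{-1,\lambda}^2&\le C\|(D-i\ell_A)b\|^2.\label{q4}
\end{align}
\end{lem}

\begin{proof}
The essential norm of $B(x_1)$ is at most $\|b\|_{L^\infty}$, which gives \eqref{q1}. The bound \eqref{q2} follows from \eqref{weyl}. Next,
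\[
P_\lambda U_b^+e=(2\lambda)^{-1}\big([\mu^2,B]+2(\p_{x_1}B)\mu-\p_{x_1}^2B\big)\exp\big(-(\mu-\lambda)x_1\big)e,
\]
and $[\mu^2,B]$ has principal symbol $-2i|\xi|Xb$. Hence $P_\lambda U_b^+e=U_{Db}^+e+O_b(\lambda^{-1})\|e\|$ in $L^2$.

The last term of \eqref{W} is $o(1)\|Vu\|\|w\|_\lambda$, so it contributes nothing to \eqref{q3}. In the other term, replace $A$ by a smooth form $A'$ with compact support in $\Omega$. The resulting operator sends $U_b^+e$ to $U_{i\ell_{A'}b}^+e+O(\lambda^{-1})\|e\|$. The error in this replacement has norm in $H^{-1}$ bounded, for $\|\cdot\|_{-1,\lambda}$, by
\[
C\big\||A-A'|u\big\|+C\lambda^{-1}\big\||A-A'|\,du\big\|,\qquad u=U_b^+e.
\]
By \eqref{cluster}, the averaged trace of its square is at most $C_b\|A-A'\|^2$. Letting $A'\to A$ in $L^2$ proves \eqref{q3}. The same calculation for $L_\lambda^*U_{\bar b}^-$ produces the symbol $-\overline{(D-i\ell_A)b}$ and proves \eqref{q4}.
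\end{proof}

\begin{prop}\label{identity}
Let $(A_1,q_1)$, $(A_2,q_2)$ and $(\alpha,f)$ be dominated. Suppose that
\begin{equation}\label{id}
\int_\Omega\big(i\langle\alpha,u\,d\bar v-\bar v\,du\rangle+fu\bar v\big)dV=0
\end{equation}
for all $H^1(\Omega)$ solutions of $L_{g,A_2,q_2}^*v=0$, and for all $u$ in a subspace of finite codimension of the $H^1(\Omega)$ solutions of $L_{g,A_1,q_1}u=0$. If $b_1,b_2\in L^\infty(J\times SN)$ satisfy
\[
(D+i\ell_{A_1})b_1=0,\qquad(D-i\ell_{A_2})b_2=0,
\]
then $\int\ell_\alpha b_1b_2=0$. If $\alpha=0$, then also $\int fb_1b_2=0$.
\end{prop}

\begin{proof}
Let $\mathcal M_\lambda(u,v)$ be the left side of \eqref{id} evaluated at $(e^{-\lambda x_1}u,e^{\lambda x_1}v)$. For the first assertion, divide it by $2\lambda$. In both cases
\begin{equation}\label{Mbound}
|\mathcal M_\lambda(u,v)|\le C\tn u\,\tn v.
\end{equation}

Fix $K\ge1$ and $\e,\theta\in(0,1)$. By Friedrichs' lemma there are smooth $b_j'$ on $\overline I\times SN$, bounded independently of $\theta$, which are $\theta$-close to $b_j$ in $L^2$ and solve the transport equations up to errors of $L^2$ norm at most $\theta$. Put $U_1=U_{b_1'}^+$ and $U_2=U_{\overline{b_2'}}^-$. In the basis $e_k$ the exponential factors cancel, so \eqref{weyl} gives
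\begin{equation}\label{trace}
\Av\tr\mathcal M_\lambda(U_1e,U_2e)=i\int\ell_\alpha b_1'b_2'\quad\text{or}\quad\int fb_1'b_2',
\end{equation}
respectively.

By Proposition \ref{solve}, for large $\lambda$ there is a subspace $E'\subset E_\lambda$, of codimension at most $5\e\lambda^{n-2}$, on which we have linear corrections $r_1,r_2$ making
\[
e^{-\lambda x_1}(U_1e+r_1e),\qquad e^{\lambda x_1}(U_2e+r_2e)
\]
exact solutions to which \eqref{id} applies. Lemma \ref{quasi} gives
\[
\Av\tr\tn{U_je}^2\le C,\qquad\Av\tr_{E'}\tn{r_je}^2\le C_\e\theta^2.
\]
Since $\mathcal M_\lambda(U_1e+r_1e,U_2e+r_2e)=0$, the subspace $E'$ contributes at most $C_\e\theta$ to the modulus of \eqref{trace}.

On the orthogonal complement $E''$ of $E'$, we use \eqref{q1} to get
\[
\tr_{E''}\tn{U_je}^2\le CK^2\e\lambda^{n-2}+C\tr\|V1_{\{V>K\}}U_je\|^2.
\]
By \eqref{Mbound} and \eqref{q2}, the modulus of \eqref{trace} is thus at most
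\[
C_\e\theta+CK^2\e+C\int_{\{V>K\}}V^2.
\]
Let $\theta\to0$, then $\e\to0$, and then $K\to\infty$.
\end{proof}

\section{Analyticity along the fibres for the transport equation}\label{s4}

We recall some facts from \cite[Sections 2 and 3]{PSU}. A function $v$ on $SN$ is a sum $\sum_{m\ge0}v_m$ of fibrewise spherical harmonics. We have $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$ and $X_+^*=-X_-$. For a smooth harmonic $v$ of degree $m\ge1$, the Pestov identity reads
\begin{equation}\label{pestov}
(2m+n-2)\|X_+v\|^2=(2m+n-4)\|X_-v\|^2+\|\nabla^{\rm h}v\|^2-(\mathcal R\nabla^{\rm v}v,\nabla^{\rm v}v).
\end{equation}
Here $\nabla^{\rm h}$ and $\nabla^{\rm v}$ are the horizontal and vertical gradients, and $\mathcal R=\operatorname{Riem}(\cdot,\omega)\omega$. Since $\|\nabla^{\rm v}v\|^2=m(m+n-3)\|v\|^2$, it follows that
\begin{equation}\label{crude}
\|X_-v\|^2\le(1+C/m)\|X_+v\|^2+Cm\|v\|^2.
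\end{equation}

Let $u$ be as in Theorem \ref{transport}, with support in $|x_1|<R$. In a flow box over $N_0$, testing $u$ in the variables transversal to $X$ gives a holomorphic function of $x_1-it$ which vanishes for large $x_1$. Thus $u=0$ over $\R\times N_0$. Let $u_0$ be the fibre average of $u$, and define
\[
w(z)=\int e^{izx_1}(u-u_0)\,dx_1,\qquad z=\xi+i\eta\in\C.
\]
Then $w(z)$ has zero fibre average and vanishes over $N_0$, and $(X+z)w(z)$ has degree at most one. The next statement is proved in Appendix \ref{app}.

\begin{prop}\label{smooth}
The function $w$ is entire with values in $C^\infty(SN)$, and for all $k$ and all $\e>0$,
\begin{equation}\label{growth}
\|w(z)\|_{H^k}\le C_{k,\e}e^{R|\eta|+\e|z|}.
\end{equation}
\end{prop}

We must show that $w\equiv0$. Division by the order of vanishing at $z=0$ preserves all the properties just listed. It therefore suffices to deduce from these properties that $w(0)=0$. In this section we prove the following.

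\begin{prop}\label{analytic}
There are $c,C>0$ such that $\|w_m(0)\|\le Ce^{-cm}$ for all $m$.
\end{prop}

Let $k_0\ge4$ be a constant to be chosen, and let $T\ge k_0$ be an integer. Put
\[
\psi(m)=k_0\log\frac mT-\frac{T^2}m,\qquad
v(z)=\sum_{m\ge T}e^{\psi(m)}w_m(z),\qquad\Phi_T(z)=\log\|v(z)\|.
\]
The function $\Phi_T$ is subharmonic, or identically $-\infty$. With $P=e^\psi Xe^{-\psi}$ we have
\begin{equation}\label{source}
(P+z)v=F:=e^\psi(X_-w_T-X_+w_{T-1}),\qquad\|F\|\le Ce^{-T}\|w\|_{H^1}.
\end{equation}
Write $\kappa_m=T^2/m$ and $l_m=k_0+\kappa_m$. When $v(z)\ne0$, let $\E$ denote the mean over $m$ with probabilities $\|v_m\|^2/\|v\|^2$. A prime denotes $\p_z$.

\begin{lem}\label{curv}
There are $k_0$ and $c>0$, depending only on $N$, with the following property. At any point where $|z|\le T$, $v\ne0$ and
\begin{equation}\label{negl}
\|F'\|+(1+|\nabla\Phi_T|)\|F\|\le\|v\|/2,
\end{equation}
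we have
\[
\Delta_z\Phi_T\ge\frac c{\E(l_m+\xi^2/l_m)}.
\]
\end{lem}

\begin{proof}
All constants below are independent of $k_0$. For $m\ge T-1$, the differences $h_m=\psi(m+1)-\psi(m)$ satisfy
\[
h_{m-1}\asymp h_m\asymp l_m/m\le C,\qquad|h_m-h_{m-1}|\le Ch_m/m.
\]
Setting $a_m=X_+v_{m-1}$ and $b_m=X_-v_{m+1}$, we have
\begin{equation}\label{PP}
(Pv)_m=e^{h_{m-1}}a_m+e^{-h_m}b_m,\qquad(P^*v)_m=-e^{-h_{m-1}}a_m-e^{h_m}b_m.
\end{equation}
Let $y=(P+z)^*v$. Then $\|y\|^2-\|F\|^2=\|P^*v\|^2-\|Pv\|^2$, which equals
\[
\sum_m\Big(2\sinh(2h_{m-1})\|X_-v_m\|^2-2\sinh(2h_m)\|X_+v_m\|^2+4\sinh(h_m-h_{m-1})\Re(a_m,b_m)\Big).
\]
By \eqref{crude},
\begin{equation}\label{y1}
\|y\|^2\le\|F\|^2+C\sum_m\Big(l_m\|v_m\|^2+\frac{h_m}m\big(\|a_m\|^2+\|b_m\|^2\big)\Big).
\end{equation}

The system \eqref{PP} expresses $(Pv)_m$ and $h_m^{-1}((P+P^*)v)_m$ through $a_m,b_m$ by a matrix which is bounded together with its inverse. Moreover, $Pv=F-zv$ and $(P+P^*)v=F+y-2\xi v$. Since $|z|\le2m$, we obtain
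\[
\frac{h_m}m\big(\|a_m\|^2+\|b_m\|^2\big)\le C\|F_m\|^2+\frac C{l_m}\|y_m\|^2+C\Big(l_m+\frac{\xi^2}{l_m}\Big)\|v_m\|^2.
\]
Fix $k_0$ large enough to absorb the terms with $y_m$ in \eqref{y1}. This gives
\begin{equation}\label{y2}
\|y\|^2\le C\|v\|^2\,\E(l_m+\xi^2/l_m).
\end{equation}

Write $v'=\sigma v+v^\perp$ with $v^\perp\perp v$. Then $|\sigma|=|\nabla\Phi_T|$ and $\Delta_z\Phi_T=2\|v^\perp\|^2/\|v\|^2$. Differentiating \eqref{source} and using \eqref{negl}, we find
\[
|(v^\perp,y)|=|(F'-v-\sigma F,v)|\ge\|v\|^2/2.
\]
Hence $\Delta_z\Phi_T\ge\|v\|^2/(2\|y\|^2)$, and \eqref{y2} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{analytic}]
Fix $\e\in(0,1)$, to be chosen depending only on $N$, and let $R'=R+1$. By \eqref{growth}, uniformly in $T$,
\[
\Phi_T(z)\le\Theta(z):=R'|\eta|+\e|\xi|+C_0.
\]
Let $\tau$ be a large integer, and put $T_j=2^j\tau$ and $t_j=2^{-j}\tau$ for $j\ge0$. On the half disc $|z|\le\tau$, $\eta\ge0$, consider
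\[
B_j(z)=R'\eta+\frac{2\e}\pi\Im\Big(z\log\frac z{i\tau}\Big)+2\e\sqrt{\xi^2+(1+t_j)^2}+t_j+C_0+1.
\]
We claim that $\Phi_{T_j}\le B_j$ for all $j$.

We have
\[
\Im\Big(z\log\frac z{i\tau}\Big)=\eta\log\frac{|z|}\tau+\xi\Big(\arg z-\frac\pi2\Big),
\]
and the last term lies in $[-\pi|\xi|/2,0]$. Therefore
\[
B_j\ge\Theta+1+t_j-\eta\log(\tau/|z|)\ge\Theta-\tau/2.
\]
In particular $B_j\ge\Theta$ if $j=0$, if $|z|\le1/\tau$, or if $z$ is on the boundary of the half disc. Also $\Phi_{T_j}\to-\infty$ uniformly on the half disc as $j\to\infty$. So if the claim fails, $\Phi_{T_j}(z)-B_j(z)$ has a positive maximum over $(j,z)$, at which $j\ge1$, $z$ is interior and $|z|>1/\tau$.

At this point $|\nabla\Phi_{T_j}|=|\nabla B_j|\le C\log\tau$ and $\|v\|\ge e^{\Theta-\tau/2}$. On the other hand, \eqref{source}, \eqref{growth} and Cauchy's estimate give $\|F\|+\|F'\|\le Ce^{\Theta-\tau}$. Thus \eqref{negl} holds for large $\tau$, with $T=T_j$.

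To estimate the mean in Lemma \ref{curv}, compare $j$ with $j\pm1$. Maximality yields
\begin{align*}
\E\,e^{3\kappa_m/2}&\le e^{2(\Phi_{T/2}-\Phi_T)}\le e^{2(B_{j-1}-B_j)}\le e^{6t_j},\\
4^{-k_0}\E\big(e^{-6\kappa_m}1_{\{m\ge2T\}}\big)&=e^{2(\Phi_{2T}-\Phi_T)}\le e^{2(B_{j+1}-B_j)}\le e^{-t_j}.
\end{align*}
By Jensen's inequality the first line gives $\E\kappa_m\le4t_j$. If $\kappa_m\le t_j/12$ then $m\ge2T$, so by the second line this event has probability at most $4^{k_0}e^{-t_j/2}$. Consequently $\E l_m\le C(1+t_j)$ and $\E l_m^{-1}\le C/(1+t_j)$. It follows that
\[
c_1\frac{1+t_j}{\xi^2+(1+t_j)^2}\le\Delta_z\Phi_{T_j}\le\Delta_zB_j\le2\e\frac{1+t_j}{\xi^2+(1+t_j)^2},
\]
where $c_1>0$ depends only on $N$. Choosing $\e<c_1/2$ proves the claim.

The same argument applies in the lower half disc. On the circle $|z|=\theta\tau$, $0<\theta<1$, we thus have
\[
\Phi_{T_j}(z)\le\Big(R'+\frac{2\e}\pi\log\theta\Big)|\eta|+2\e|\xi|+3t_j+C.
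\]
Fix $\theta$ small and then $j$ large, both independently of $\tau$. The mean value inequality gives $\Phi_{T_j}(0)\le-\theta\tau+C$, so
\[
\|w_m(0)\|\le C\exp(4^j\tau^2/m-\theta\tau),\qquad m\ge2^j\tau.
\]
For large $m$, take $\tau=\lfloor\theta m/(2\cdot4^j)\rfloor$.
\end{proof}

\section{Proof of Theorem \ref{transport}}\label{s5}

As in \cite{FI}, move the critical points of a Morse function into $N_0$ by a diffeomorphism. This gives $\rho\in C^\infty(N,\R)$ with $d\rho\ne0$ on $N\setminus N_0$. Fix $h_1\in(0,1]$ such that $\|w_m(0)\|\le Ce^{-6h_1m}$. For large constants $\beta,\beta'$, let $\chi$ solve
\[
\chi''=\beta e^{-\chi}\chi'^2+\beta'\chi',\qquad\chi(0)=2h_1,\quad\chi'(0)=\beta'.
\]
Regarded as a function of $\chi$, the derivative $\chi'$ solves a linear equation, and this gives $\chi'\le e^\beta\beta'(1+\chi)$. Hence $\chi$ exists on $[0,\infty)$, and there
\begin{equation}\label{chi}
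\chi'\ge\beta',\qquad\beta'\chi'\le\chi'',\qquad\beta e^{-\chi}\chi'^2\le\chi''\le(\beta+1)\chi'^2.
\end{equation}
Extend $\chi$ smoothly to $\R$. For $a\in\R$ and $T\ge1$ put
\[
h=h_a=\chi(\rho-a),\qquad\nu_m=m+\frac{n-3}2,\qquad\gamma_m=\frac{h_1m^2}{m+T}.
\]

\begin{prop}\label{carl2}
One can choose $\beta,\beta',m_0$ and $C$, independently of $a$ and $T$, so that the following holds. Let $v=\sum_{m\ge m_0}v_m$ be smooth and supported over $\{\rho\ge a\}\setminus N_0$. If the $H^1$ norms of $u_m=e^{\nu_mh-\gamma_m}v_m$ decrease rapidly in $m$, then
\[
\sum_m\|u_m\|^2\le C\sum_m\|e^{\nu_{m-1}h-\gamma_{m-1}}(Xv)_m\|^2.
\]
\end{prop}

\begin{proof}
Until the last paragraph, constants depend only on $N,N_0,\rho,h_1$. All computations take place over $\{\rho\ge a\}\setminus N_0$. Let $\rr=X\rho$ and $\bb=Xh=\chi'\rr$. Multiplication by these functions splits into parts $\rr_\pm,\bb_\pm$ which change the degree by $\pm1$. On harmonics of degree $m$ define
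\[
Y_\pm=X_\pm-\nu_m\bb_\pm,\qquad Z_\pm=X_\pm+\nu_m\bb_\pm.
\]
The functions $s_m=\exp(-2h+\gamma_{m+1}-\gamma_{m-1})$ satisfy
\[
s_m\le e^{-h}\le e^{-2h_1},\qquad|s_{m\pm1}-s_m|\le Cs_m/m,\qquad Xs_m=-2s_m\bb.
\]
The right side of the desired estimate is $C\sum\|p_m\|^2$, where we set
\[
p_m=Y_+u_{m-1}+s_mY_-u_{m+1},\qquad\tilde p_m=Z_-u_{m+1}+s_mZ_+u_{m-1}.
\]
We shall bound $\mathcal Q=\sum(\|p_m\|^2-\|\tilde p_m\|^2)$ from below, up to multiples of
\[
\mathcal E=\sum_mm\|e^{-h/2}\bb u_m\|^2,\qquad
\mathcal F=\sum_m\frac1m\big(\|Y_+u_m\|^2+\|Z_-u_m\|^2\big).
\]
Since $Z_\pm-Y_\pm=2\nu_m\bb_\pm$ and $s_m\le e^{-2h_1}<1$, the definitions of $p_m,\tilde p_m$ can be solved for $Y_+u_{m-1}$ and $Z_-u_{m+1}$. This gives
\begin{equation}\label{F}
\mathcal F\le\frac C{m_0}\sum_m(\|p_m\|^2+\|\tilde p_m\|^2)+C\mathcal E.
\end{equation}

We now expand $\mathcal Q$. For $s=s_m$, integration by parts gives
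\[
\|sY_-u_m\|^2-\|sZ_+u_m\|^2=\|sZ_-u_m\|^2-\|sY_+u_m\|^2+2\nu_m\big(X(s^2\bb)u_m,u_m\big)
\]
and
\begin{multline*}
(sY_+u_{m-1},Y_-u_{m+1})-(sZ_+u_{m-1},Z_-u_{m+1})\\
=2\nu_{m-1}\big(X(s\bb)u_{m-1},u_{m+1}\big)-4(sX_+u_{m-1},\bb_-u_{m+1}).
\end{multline*}
After summation, the last term is $O(\mathcal E+\mathcal F)$. So are the terms in which $X$ falls on $s$, and the errors from replacing $s_{m\pm1}$ by $s_m$ in the squares. With $\theta_m=(1-s_m^2)^{1/2}$ we have $X\theta_m=2s_m^2\bb/\theta_m$, so $\theta_m$ can be commuted with $Y_+$ and $Z_-$ at the same cost. Thus
\begin{multline}\label{Q}
\mathcal Q\ge\sum_m\Big(\|Y_+(\theta_mu_m)\|^2-\|Z_-(\theta_mu_m)\|^2+2\nu_m\big(s_m^2(X\bb)u_m,u_m\big)\\
+4\nu_{m-1}\Re\big(s_m(X\bb)u_{m-1},u_{m+1}\big)\Big)-C(\mathcal E+\mathcal F).
\end{multline}

To estimate the first two terms we use the metric $e^{2h}g_0$, identifying its sphere bundle with $SN$. Its geodesic vector field is $e^{-h}(X+\langle\nabla h,\nabla^{\rm v}\rangle)$. For a harmonic $U$ of degree $m$, the product rule for the spherical Laplacian gives
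\begin{equation}\label{vert}
\langle\nabla\rho,\nabla^{\rm v}U\rangle=-m\rr_+U+(m+n-3)\rr_-U.
\end{equation}
Hence the operators $X_+$ and $X_-$ of the new metric send $e^{-(n-3)h/2}U$ to $e^{-(n-1)h/2}Y_+U$ and $e^{-(n-1)h/2}Z_-U$. If $K$ is the sectional curvature of $g_0$ on a plane $\Sigma$, that of the new metric is
\[
e^{-2h}\big(K-\tr_\Sigma\nabla^2h-|(\nabla h)^\perp|^2\big),
\]
where $\perp$ denotes the component normal to $\Sigma$. Therefore \eqref{pestov} for the new metric implies
\[
\Big(1+\frac Cm\Big)\|Y_+U\|^2-\|Z_-U\|^2\ge\frac1{2m+n-4}\int_{SN}\big(\chi''I_1+\chi'^2I_2-C\chi'|\nabla^{\rm v}U|^2\big),
\]
where
\[
I_1=\rr^2|\nabla^{\rm v}U|^2+|\langle\nabla\rho,\nabla^{\rm v}U\rangle|^2,\qquad I_2=|d\rho|^2|\nabla^{\rm v}U|^2-I_1\ge0.
\]
Let $|\cdot|_S$ be the $L^2$ norm on a fibre. By \eqref{vert} and integration by parts on the sphere, the fibre integral of $I_1$ is at least $2m^2|\rr U|_S^2-C|U|_S^2$. Put $\delta=1/(\beta+1)$, so that $\chi'^2\ge\delta\chi''$. Since $|d\rho|\ge c$, the right side of the preceding inequality is at least
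\begin{equation}\label{gain}
\int_N\Big(m\chi''\big((1-\delta)|\rr U|_S^2+c\delta|U|_S^2\big)-C(\chi''+m\chi')|U|_S^2\Big).
\end{equation}

For the remaining terms of \eqref{Q} we use $X\bb=\chi''\rr^2+O(\chi')$. On each fibre, $(\rr^2u_{m-1},u_{m+1})_S=(\rr_+u_{m-1},\rr_-u_{m+1})_S$, and so
\begin{align*}
\sum_m4\nu_{m-1}s_m|(\rr^2u_{m-1},u_{m+1})_S|
&\le\sum_m2\nu_{m-1}s_m\big(|\rr_+u_{m-1}|_S^2+|\rr_-u_{m+1}|_S^2\big)\\
&\le\sum_m(2ms_m+C)|\rr u_m|_S^2.
\end{align*}
Apply \eqref{gain} with $U=\theta_mu_m$, and note that $\theta_m^2+2s_m^2-2s_m=(1-s_m)^2$. Using \eqref{F} with $m_0$ large, and \eqref{chi} to bound $\mathcal E$ and $\chi'$, we arrive at
\[
2\sum_m\|p_m\|^2\ge\sum_m\int_Nm\chi''\Big[\Big((1-e^{-2h_1})^2-\frac C\beta\Big)|\rr u_m|_S^2+\Big(c\delta-\frac C{m_0}-\frac C{\beta'}\Big)|u_m|_S^2\Big].
\]
Choose $\beta$ large, and then $\beta'$ and $m_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transport}]
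Let $v=w(0)$, so that $Xv$ has degree at most one. We may take $m_0\ge3$. Define $t_1$ by $\chi(t_1)=3h_1$, and choose a smooth function $\vartheta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[t_1,\infty)$. Set $\vartheta_a=\vartheta(\rho-a)$ and $v^a=\vartheta_a\sum_{m\ge m_0}v_m$. Then
\begin{equation}\label{Xva}
Xv^a=(X\vartheta_a)\sum_{m\ge m_0}v_m+\vartheta_a(X_-v_{m_0}-X_+v_{m_0-1}).
\end{equation}
We claim that for all $a\le\max\rho$, with $C$ independent of $a$ and $m$,
\begin{equation}\label{slide}
\|e^{mh_a}v_m^a\|\le C\exp\big(\nu_{m_0}\chi(\max\rho-a)\big).
\end{equation}

This is trivial for $a=\max\rho$. Suppose that it holds for $a$, and let $a'<a$ be so close to $a$ that $\chi(t+a-a')\le\chi(t)+h_1/2$ for $0\le t\le t_1+\max\rho-a$. Put $u_m=e^{\nu_mh_{a'}-\gamma_m}v_m^{a'}$, and note that $\gamma_m\ge h_1(m-T)$. Where $\rho\ge a+t_1$ we use \eqref{slide}, and on the rest of the support we use $h_{a'}\le4h_1$. This shows that $\|u_m\|\le C_{a,T}e^{-h_1m/2}$.

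Every norm $\|u_m\|_{H^k}$ grows at most exponentially in $m$, at a rate independent of $k$. By interpolation with $k$ large, $\|u_m\|_{H^1}$ also decays exponentially. Hence Proposition \ref{carl2} applies to $v^{a'}$. The first term of \eqref{Xva} is supported where the weight $h_{a'}$ is at most $3h_1$, so its contribution is bounded independently of $a'$ and $T$. The second term has degree at most $m_0$. Letting $T\to\infty$ gives \eqref{slide} for $a'$. The permitted step $a-a'$ is uniform on bounded sets, and the claim follows.

Now let $a\to-\infty$. Eventually $\vartheta_a=1$. Moreover $\min h_a\to\infty$, and $\max h_a\le C\min h_a$ because $\chi'\le C\chi$. Thus \eqref{slide} forces $v_m=0$ for all large $m$.

If $v\ne0$, its top component $v_m$ has $m\ge1$ and satisfies $X_+v_m=0$. In other words, it is a trace-free conformal Killing tensor. By \cite{DS}, such a tensor on a connected manifold of dimension at least two is zero if it vanishes on a hypersurface. Since $v_m=0$ over $N_0$, this is a contradiction. Hence $w(0)=0$, as required.
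\end{proof}

\section{Determining the magnetic field in Theorem \ref{main}}\label{s6}

For $y\in SN$ and $\zeta=x_1-it$, write $u_y(\zeta)=u(x_1,\phi_ty)$. By Fubini's theorem in flow boxes, locally integrable functions satisfy $Du=F$ exactly when $2\p_{\bar\zeta}u_y=F_y$ for almost every $y$. For $F\in L^1(\R\times SN)$ supported in $|x_1|\le R$, define $GF$ by
\[
(GF)_y=k*F_y,\qquad k(\zeta)=\frac{e^{\zeta^2}}{2\pi\zeta}.
\]
The kernel has Gaussian decay in vertical strips. Thus $G$ is bounded on each $L^r$, locally in $x_1$, and $DGF=F$.

\begin{lem}\label{leaf}
Let $F\in L^1(\R\times SN)$ be supported in $|x_1|\le R$.

\textup{(i)} If $\int Fh=0$ for all $h\in L^\infty(J\times SN)$ with $Dh=0$, then $GF=0$ for $|x_1|>R$.

\textup{(ii)} If $F\in L^p$, there are $\psi_K\in L^p(J\times SN)$, $K\ge0$, such that $D\psi_K=0$, $\Re\psi_K\ge(|GF|-K)_+$, and $\psi_K\to0$ in $L^p$ as $K\to\infty$.
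\end{lem}

\begin{proof}
(i) For $|a|>3R$ and $b\in C^\infty(SN)$ we have $\int GF(a,y)b(y)\,dy=\int Fh$, where
\[
h(x_1,y)=\int k(a-x_1-is)b(\phi_sy)\,ds.
\]
This function is bounded on $J\times SN$ and satisfies $Dh=0$. Hence $GF=0$ for $|x_1|>3R$, and then for $|x_1|>R$ by analytic continuation.

(ii) Since $p>2$, H\"older's inequality gives $|GF(x_1,y)|\le\Phi(\phi_sy)$ for $x_1\in J$ and $|s|\le1$, where
\[
\Phi(y)=C\Big(\iint e^{-t^2}|F(x_1,\phi_ty)|^p\,dx_1dt\Big)^{1/p}\in L^p(SN).
\]
Take
\[
\psi_K(x_1,y)=C'\int\frac{(\Phi-K)_+(\phi_sy)}{\cos\big((x_1+is)/(3R)\big)}\,ds.
\]
The kernel decays exponentially in $s$. Its real part is positive, and is bounded below for $|s|\le1$. All the assertions follow when $C'$ is large.
\end{proof}

Assume from now on that the Cauchy data agree. Write $L_j=L_{g,A^{(j)},q^{(j)}}$ and $\alpha=A^{(1)}-A^{(2)}$. Given a solution $u_1\in H^1(\Omega)$ of $L_1u_1=0$, replace it in $M$ by a solution for $L_2$ with the same Cauchy data. This gives
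\begin{equation}\label{extension}
u_2\in H^1(\Omega),\qquad L_2u_2=0\text{ in }\Omega,\qquad u_2=u_1\text{ in }\Omega\setminus M,
\end{equation}
and we may choose $u_2$ linearly in $u_1$. Pair the equation $L_2(u_2-u_1)=(L_1-L_2)u_1$ with any solution of $L_2^*v=0$. We obtain \eqref{id} with
\[
f=\langle A^{(1)},A^{(1)}\rangle-\langle A^{(2)},A^{(2)}\rangle+q^{(1)}-q^{(2)}.
\]

By Lemma \ref{leaf}(ii) there is $\psi\in L^p(J\times SN)$ with $D\psi=0$ and $\Re\psi\ge|G\ell_{A^{(1)}}|+|G\ell_{A^{(2)}}|$. For bounded $h$ with $Dh=0$, we apply Proposition \ref{identity} to the bounded amplitudes
\[
b_1=h\exp(-iG\ell_{A^{(1)}}-\psi),\qquad b_2=\exp(iG\ell_{A^{(2)}}-\psi).
\]
We then do the same with the two operators interchanged. With $\Psi_\pm=\mp iG\ell_\alpha-2\psi$, the result is $\int h\,De^{\Psi_\pm}=0$. By Lemma \ref{leaf}(i), the functions
\[
H_\pm=e^{\Psi_\pm}-G(De^{\Psi_\pm})\in L^p(J\times SN)
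\]
satisfy $DH_\pm=0$, and $H_\pm=e^{\Psi_\pm}$ for $|x_1|>R$.

As in \cite{DKSjU,KU}, we now take a holomorphic logarithm. Analytic continuation gives $H_+H_-=e^{-4\psi}$ on almost every strip. So $H_+$ has no zeros there, and
\[
\big|\log|H_+|\big|\le|H_+|+|H_-|+4|\psi|\in L^1(J\times SN).
\]
Choose the branch of $\log H_+$ which equals $\Psi_+$ for $x_1<-R$. The derivative of a holomorphic function is controlled by local integrals of the modulus of its real part. Hence $\p_{x_1}\log H_+$, and therefore $\log H_+$, is locally integrable on $J\times SN$.

The function $\varphi=-i(\Psi_+-\log H_+)$ satisfies $D\varphi=-\ell_\alpha$. It vanishes for $x_1<-R$ and is independent of $x_1$ for $x_1>R$. Theorem \ref{transport} applies to $\p_{x_1}\varphi$, and shows that $\varphi$ is independent of $\omega$. Thus
\[
A^{(2)}=A^{(1)}+d\varphi.
\]
In particular $\varphi\in H^1(\Omega)$, $|d\varphi|\le V$, and $\varphi$ is locally constant outside $M$. The two ends of $\Omega$ are joined through $I\times N_0$, so $\varphi=0$ for $|x_1|\ge R$.

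\section{Determining the electric potential and completing the proof of Theorem \ref{main}}\label{s7}

The gauge $e^{i\varphi}$ may be unbounded. An argument of Agmon's type \cite{Ag} shows that it nevertheless acts on solutions.

\begin{lem}\label{gauge}
If $(A,q)$ is dominated and $u\in H^1(\Omega)$ solves $L_{g,A,q}u=0$, then $e^{i\varphi}u\in H^1(\Omega)$.
\end{lem}

\begin{proof}
By \eqref{form}, a bounded function with differential $O(1+V)$ is a multiplier on $H^1(\Omega)$. It therefore suffices to treat $e^\sigma u$, where $\sigma=-\Im\varphi$. Let $\chi\in C_0^\infty(I)$ equal one near $[-R,R]$, and put $a_k=\chi e^{\min(\sigma,k)}$ and $U_k=a_ku$. Testing the equation with $a_k^2\bar u$ and taking real parts gives
\[
\|dU_k\|^2\le C\|VU_k\|^2+C\|u\,da_k\|^2\le C\|VU_k\|^2+C\|u\|^2.
\]
By \eqref{form} and Sobolev's inequality, for every $K\ge0$,
\[
\|U_k\|_{H^1}\le C\|U_k\|+C\|u\|\le Ce^K\|u\|+C\operatorname{vol}(\{\sigma>K\})^{1/n}\|U_k\|_{H^1}.
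\]
Fix $K$ large, absorb the last term, and let $k\to\infty$.
\end{proof}

\begin{lem}\label{density}
If the hypotheses of Proposition \ref{identity} on \eqref{id} hold with $A_1=A_2=A$ and $\alpha=0$, then $f=0$.
\end{lem}

\begin{proof}
Take $\psi_K$ from Lemma \ref{leaf}(ii) with $F=\ell_A$. For bounded $h$ with $Dh=0$, the amplitudes $h\exp(-iG\ell_A-\psi_K)$ and $\exp(iG\ell_A-\psi_K)$ are bounded. Hence $\int fhe^{-2\psi_K}=0$, and dominated convergence gives $\int fh=0$. By Lemma \ref{leaf}(i), $u=Gf$ has compact support.

Theorem \ref{transport} shows that $u$ is independent of $\omega$ and vanishes over $N_0$. The equation $\p_{x_1}u-i\,du(\omega)=f(x)$ then gives $d_{x'}u=0$. As $N$ is connected, $u=0$ and $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L_3=L_{g,A^{(1)},q^{(2)}}$. For $u_1,u_2$ as in \eqref{extension}, put $u_3=e^{i\varphi}u_2$. Lemma \ref{gauge} gives $u_3\in H^1(\Omega)$. Applied to the harmonic function $1$, it also gives $e^{i\varphi}\in H^1(\Omega)$. For $v\in C_0^\infty(\Omega)$ we may therefore write
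\[
\mathcal B_{A^{(1)},q^{(2)}}(u_3,v)=\mathcal B_{A^{(2)},q^{(2)}}(u_2,e^{i\varphi}v)=0.
\]
Thus $L_3(u_3-u_1)=(q^{(1)}-q^{(2)})u_1$, and $u_3-u_1$ is supported in $|x_1|\le R$. Pairing with solutions of $L_3^*v=0$ and applying Lemma \ref{density}, we get $q^{(1)}=q^{(2)}$.

It remains to find the boundary values of $\varphi$. Now $u_3-u_1$ is an $H^1$ solution for $L_1$ supported in $|x_1|\le R$. Such solutions satisfy $\|u\|_{H^1}\le C\|u\|$ by \eqref{form}, so they form a finite dimensional space by Rellich's theorem. Hence $u_3=u_1$ for all $u_1$ in a subspace of finite codimension.

Let $O$ be a component of $\Omega\setminus M$ on which the constant $e^{i\varphi}$ differs from $1$. Then $O\subset[-R,R]\times M_0$. Since $u_3=e^{i\varphi}u_1$ in $O$, every $u_1$ in this subspace vanishes in $O$. We may add $1_O$ to $V$, because our arguments use only \eqref{form}, $V\in L^p$, and the inclusion of the support of $V$ in $[-R,R]\times M_0$. Lemma \ref{density} with $f=1_O$ then gives a contradiction. Thus $\varphi\in2\pi\Z$ outside $M$, and taking traces gives $e^{i\varphi}|_{\p M}=1$.
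\end{proof}

\appendix
\section{Regularity for the transport equation}\label{app}

Here we prove Proposition \ref{smooth}. We may assume that $u_0=0$. Let $\Gamma\subset T^*SN$ be the bundle of covectors which annihilate the fibres of $\pi:SN\to N$. Write $(\xi_1,\theta)$ for covectors on $\R\times SN$. Since $Du$ has finite degree, $\operatorname{WF}(Du)\subset\{\theta\in\Gamma\}$.

The real and imaginary parts of $D$ are commuting, independent vector fields. By the propagation theorem of Duistermaat and H\"ormander \cite[Section 7.2]{DH}, \cite[Section 26.2]{H4}, the set $\operatorname{WF}(u)\setminus\operatorname{WF}(Du)$ lies in the characteristic set and is invariant, outside $\operatorname{WF}(Du)$, under both Hamilton flows. One of these flows is translation in $x_1$. As $u$ has compact support, we conclude that $\operatorname{WF}(u)\subset\{\theta\in\Gamma\}$.

Let $Q$ be a pseudodifferential operator of order zero on $SN$, microlocally equal to the identity near $\Gamma\setminus0$. Then $(1-Q)u$ is regular where $|\theta|\ge|\xi_1|$. In the complementary cone, derivatives on $SN$ are controlled by derivatives in $x_1$. So for each $k$, $(1-Q)u$ is a distribution in $x_1$ with values in $H^k(SN)$. The Paley--Wiener theorem gives, for some $s$ and all $k$,
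\begin{equation}\label{PW}
\|w(z)\|_{H^{-s}}+\|(1-Q)w(z)\|_{H^k}\le C_k(1+|z|)^{C_k}e^{R|\eta|}.
\end{equation}

Write $(X+z)w=F=f+\alpha(\omega)$. Subtracting $\pi^*(-\Delta)^{-1}d^*\alpha$ from $w$, we can arrange that $d^*\alpha=0$. This preserves \eqref{PW}, since $(1-Q)\pi^*$ is smoothing. It suffices to prove \eqref{growth} for the modified $w$, because the original one is recovered by removing the fibre average.

Let $\delta>0$ be smaller than the injectivity radius, and let $\chi\in C_0^\infty(-\delta,\delta)$ equal one near zero. Put $T_\psi=\int\psi(t)\phi_t^*\,dt$. For smooth $\psi$, the wave front relation of $T_\psi$ is contained in the graph of the lifted flow on $\{\theta(X)=0\}$, at times in the support of $\psi$. Short geodesics have no conjugate points, so for $0<|t|<\delta$ this flow moves every nonzero covector of $\Gamma\cap\{\theta(X)=0\}$ out of $\Gamma$.

Choose the microsupport of $Q$ close enough to $\Gamma$. Then $QT_\psi Q$ is smoothing for all smooth $\psi$ supported in $\operatorname{supp}\chi'$, with bounds given by seminorms of $\psi$. For $\psi_\pm=1_{\{\pm t>0\}}\chi'(t)e^{zt}$, \eqref{PW} therefore yields
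\begin{equation}\label{far}
\|QT_{\psi_\pm}w\|_{H^k}\le C_ke^{R|\eta|+2\delta|z|}.
\end{equation}
The equation $\p_t(e^{zt}\phi_t^*w)=e^{zt}\phi_t^*F$ gives
\begin{equation}\label{flow}
T_{\chi e^{zt}}F=-T_{\psi_++\psi_-}w,\qquad
w=-\int_0^\infty\chi(t)e^{zt}\phi_t^*F\,dt-T_{\psi_+}w.
\end{equation}

Let $\Pi_1$ be the projection onto degree at most one. The operator $\Pi_1(1-Q)$ is smoothing. By \eqref{far} and \eqref{flow}, $\mathcal N_zF:=\Pi_1T_{\chi e^{zt}}F$ is $O(e^{R|\eta|+2\delta|z|})$ in every $H^k$.

Now $\mathcal N_z$ is the normal operator of the ray transform on pairs $(f,\alpha)$, restricted to short geodesics. It is a classical pseudodifferential operator of order $-1$; see \cite{DPSU}. Its principal symbol at $\sigma\in T^*N\setminus0$ is the quadratic form
\[
c|\sigma|^{-1}\int_{\omega\perp\sigma}|f+\alpha(\omega)|^2\,d\omega,\qquad c>0,
\]
which is positive definite on $\{\alpha\perp\sigma\}$. Since $e^{zt}-1$ vanishes at $t=0$, the difference $\mathcal N_z-\mathcal N_0$ has order $-2$, with seminorms $O(e^{2\delta|z|})$. As $d^*\alpha=0$, elliptic regularity gives
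\[
\|F\|_{H^{k+1}}\le C_k\big(\|\mathcal N_zF\|_{H^{k+2}}+e^{2\delta|z|}\|F\|_{H^k}\big).
\]
Starting from \eqref{PW}, induction shows that $\|F\|_{H^k}\le C_{k,\delta}e^{R|\eta|+c_k\delta|z|}$, with $c_k$ independent of $\delta$. The second identity in \eqref{flow}, together with \eqref{far}, gives a bound of the same form for $Qw$, and \eqref{PW} bounds $(1-Q)w$. Taking $\delta$ small proves \eqref{growth}. Finally, an entire function with values in distributions which is locally bounded in every $H^k$ is entire with values in $C^\infty$. \qed

\end{document}
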